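\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\F{\mathcal F}
\def\R{\mathcal R}
\def\G{\mathcal G}
\def\eps{\varepsilon}

\begin{document}

\title{Universality at the Edge for Lattice Gauge Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Combining a nonlinear form of Gaussian domination with a reduction to a one-matrix model, we prove that the extreme eigenvalues of a Wilson loop matrix in $U(N)$ or $SU(N)$ lattice gauge theory have Airy statistics as $N\to\infty$. The centring and the scale are random and can be read off from the spectrum. The result holds in every dimension, at every fixed sufficiently weak 't~Hooft coupling, and uniformly in the volume. We also prove that the spectrum is rigid and fills one arc with square root edges, and, for $U(N)$, that it has sine statistics in the bulk.
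\end{abstract}

\section{Introduction}

Lattice gauge theory \cite{Wi} is an ensemble of interacting random unitary matrices, one for each edge of a lattice. Let $d\ge2$. To every oriented edge $e$ of the torus $(\Z/L\Z)^d$ we attach a matrix $U_e\in U(N)$, with $U_{-e}=U_e^*$. The ordered product of these matrices along a path $\Gamma$ is its holonomy $U_\Gamma$. The probability law is
\begin{equation}\label{model}
\P(dU)=Z_{N,L}^{-1}\exp\Big\{-\beta N\sum_q\Re\Tr(1-U_q)\Big\}\prod_e dU_e ,
\end{equation}
where $q$ runs over the plaquettes (unit squares), $dU_e$ is the Haar measure, and $\beta>0$ is the inverse 't~Hooft coupling. This law is invariant under the gauge transformations $U_{(x,y)}\mapsto g_xU_{(x,y)}g_y^*$. For a loop $\Gamma$, they do not change the eigenvalues
\[
e^{i\theta_1},\dots,e^{i\theta_N},\qquad \pi\ge\theta_1\ge\dots\ge\theta_N>-\pi ,
\]
of the Wilson loop matrix $U_\Gamma$. We are interested in these eigenvalues as $N\to\infty$ with $\beta$ fixed.

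For $d=2$ and free boundary conditions the theory reduces to independent copies of the unitary matrix model with a linear potential \cite{GW,Wa}. For $\beta>1$ the eigenvalues of a plaquette then fill the arc $|\theta|\le2\arcsin\beta^{-1/2}$. For $d\ge3$ there is no such solution. The large $N$ limit has been constructed at strong coupling, that is, for small $\beta$ (see \cite{Ch,SZZ} and the account in \cite{Le}). A spectral edge, however, is a weak coupling phenomenon. It is seen in simulations \cite{KNN,BT,NN}, and Bursa and Teper \cite{BT} suggested that at weak coupling Wilson loops belong to the universality class of the Gaussian Unitary Ensemble (GUE).

Edge universality is well understood for a single matrix. The unitary matrix model with a linear potential was treated in \cite{Jo,BDJ}. Poplavskyi \cite{Po} treated four times differentiable potentials whose equilibrium density is supported by one arc and has square root edges. For one-matrix models and log-gases on the line see \cite{BEY,BFG,BH}. The result closest to ours is that of Figalli and Guionnet \cite{FG}. They prove universality for a fixed number of Hermitian matrices, each in a uniformly convex potential, coupled by a small interaction. The ensemble \eqref{model} is not of this type. The number of matrices is unbounded, and the quadratic part of the action is massless, so that its convexity degenerates as $L\to\infty$ even after the gauge is fixed. We know of no earlier rigorous result on the local eigenvalue statistics of \eqref{model} for $d\ge3$.

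In this paper we prove edge universality for \eqref{model} in all dimensions, at a coupling which does not depend on the volume. Our conditions are the following.

\medskip
\textbf{Condition C1.} \textit{$\Gamma$ is a fixed self-avoiding loop in $\Z^d$, of length at least four.}

\medskip
\textbf{Condition C2.} \textit{The coupling $\beta\ge\beta_0$ is fixed, and $L=L_N\ge L_0$ is an arbitrary sequence.}

\medskip
The constants $\beta_0,L_0$ are supplied by the theorem. Nothing is assumed about the limiting eigenvalue density or about uniqueness of the Gibbs state.

Let $J$ be the unit current along $\Gamma$, and let $\Delta\ge0$ be the lattice Laplacian of $\Z^d$, acting on each component of $J$. Put
\[
\sigma^2=\langle J,\Delta^{-1}J\rangle\in(0,\infty).
\]
For a plaquette $\sigma^2=2/d$. Let $\rho_{sc}(x)=(2\pi)^{-1}\sqrt{4-x^2}$, define $\gamma_j$ by $\int_{\gamma_j}^2\rho_{sc}=(j-\frac12)/N$, and set $\hat\jmath=\min\{j,N+1-j\}$. Let $\mathfrak a_1>\mathfrak a_2>\dots$ be the determinantal process with the Airy kernel
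\[
Q_{Ai}(x,y)=\frac{Ai(x)Ai'(y)-Ai'(x)Ai(y)}{x-y},
\]
and let $F_k(s)$ be the probability that $\mathfrak a_j\le s_j$ for $j=1,\dots,k$. Thus $F_1$ is the Tracy--Widom distribution \cite{TW}. Our main result is the following theorem.

\begin{thm}\label{main}
Let $d\ge2$ and $0<\eta<1$, and let $\Gamma$ satisfy {\rm C1}. There are $\beta_0,L_0$, depending only on $d,\Gamma,\eta$, such that the following holds under {\rm C2}. There exist $\sigma$-algebras $\F_N$ and $\F_N$-measurable random functions $\zeta_N$, holomorphic in $|x|<4$ and real on the real axis, with
\begin{equation}\label{close}
\big|\zeta_N(x)-\sigma\beta^{-1/2}x\big|\le\eta\,\sigma\beta^{-1/2},
\end{equation}
such that, as $N\to\infty$,
\begin{itemize}
\item[\rm(i)] for every $\xi>0$, with probability tending to one,
\[
|\theta_j-\zeta_N(\gamma_j)|\le N^{-2/3+\xi}\,\hat\jmath^{\,-1/3},\qquad j=1,\dots,N;
\]
\item[\rm(ii)] for every $k$ and $s\in\mathbb R^k$, in probability,
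\[
\P\Big(\theta_j\le\zeta_N(2)+\zeta_N'(2)\,s_jN^{-2/3},\ j=1,\dots,k\ \Big|\ \F_N\Big)\to F_k(s);
\]
\item[\rm(iii)] let $\mu_N$ be the image of $\rho_{sc}\,dx$ under $\zeta_N$, and let $\vartheta_j=N\mu_N((-\infty,\theta_j])$. If $0<\alpha<1$, $0<c<1/2$, and $G$ is a bounded measurable function of a point configuration which depends only on the points in a fixed bounded interval, then, in probability,
\[
\sup_{cN\le u_0\le(1-c)N}\Big|\frac1{2N^\alpha}\int_{|u-u_0|\le N^\alpha}G\big(\{\vartheta_j-u\}_j\big)\,du-\E_{\rm sine}G\Big|\to0 ,
\]
where $\E_{\rm sine}$ refers to the sine process of density one.
\end{itemize}
For the group $SU(N)$, statements {\rm(i)} and {\rm(ii)} hold with $\zeta_N(x)-\zeta_N(0)$ in place of $\zeta_N(x)$ in \eqref{close}.
\end{thm}

By \eqref{close}, $\zeta_N'>0$ on $[-3,3]$. Hence $\mu_N$ is supported by one arc and has square root edges. These properties are hypotheses in \cite{Po}, and here they are conclusions. By (ii), the hole probabilities of bounded sets on the edge scale converge to the Fredholm determinants of $Q_{Ai}$. The other edge is covered by the symmetry $U_e\mapsto\overline{U_e}$.

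The normalization in (ii) can be recovered from the spectrum, which gives a statement free of $\F_N$ and $\zeta_N$.

\begin{cor}\label{explicit}
For $U(N)$ or $SU(N)$, under the conditions of Theorem~\ref{main}, let $K=\lfloor N^{1/4}\rfloor$ and
\[
\theta_*=\frac{4\theta_K-\theta_{8K}}3,\qquad w_*=\frac{\theta_K-\theta_{8K}}{3\,(3\pi K/2)^{2/3}} .
\]
Then, for every $k$, the vector $\big((\theta_j-\theta_*)/w_*\big)_{j\le k}$ converges in law to $(\mathfrak a_j)_{j\le k}$.
\end{cor}

\begin{rema}
Since $L_N$ is arbitrary, the convergence is uniform in $L\ge L_0$. In particular, Corollary~\ref{explicit} holds for all infinite volume limit points of the measures \eqref{model}.
\end{rema}

\begin{rema}
We do not claim that $\zeta_N$ has a deterministic limit, and one should not expect this under C2. Simulations indicate that at $N=\infty$ large finite tori have weak coupling phases in which the cubic symmetry is spontaneously broken \cite{KNN}. The law of a given plaquette should then be a true mixture. We also note that $\beta_0$ depends on $\Gamma$, so the theorem does not address the continuum limit.
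\end{rema}

The proof isolates one Hermitian matrix, $H\propto-i\log U_\Gamma$, and conditions on all other degrees of freedom. The coordinates are chosen so that, by the Bianchi identity, the rest of the lattice acts on $H$ at leading order only through a spatial average of the curvature. This average is small in operator norm, uniformly in the volume. The conditional law of $H$ is therefore a small perturbation of the GUE.

Section~\ref{s:gd} contains the Gaussian domination inequality which controls the average. In Section~\ref{s:main} we derive Theorem~\ref{main} from four lemmas. Three of them are proved in Section~\ref{s:aux}. The fourth is proved in the Appendix, which also states the known results that we use.

\section{Gaussian Domination}\label{s:gd}

We write $\|A\|$ for the operator norm, $A\cdot B=\Re\Tr A^*B$, $|A|^2=A\cdot A$, and $\tr=N^{-1}\Tr$. For vectors and for families of matrices, $|\cdot|$ is the Euclidean norm. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $Ce^{-cN}$, where $C,c>0$ do not depend on $N$ or $L$. Recall that a gauge transformation can set $U_e=1$ on any given forest. The remaining matrices are then distributed according to \eqref{model} with these values inserted.

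Fix a direction $\mu$ and two neighbouring hyperplanes $\Pi=\{x_\mu=k\}$ and $\Pi'=\{x_\mu=k+1\}$. By a gauge transformation supported on $\Pi'$, set $U_e=1$ on the edges joining them. For an edge $e$ of $\Pi$, let $X_e$ be the matrix on $e$ and $Y_e$ the matrix on the parallel edge of $\Pi'$. The plaquette $q(e)$ between these two edges satisfies
\[
U_{q(e)}=X_eY_e^*,\qquad \Re\Tr(1-U_{q(e)})=\tfrac12|X_e-Y_e|^2 .
\]
With $b=\beta N$, the joint law of $X=(X_e)$ and $Y=(Y_e)$ is therefore
\begin{equation}\label{slab}
e^{-b|X-Y|^2/2}\,\mathcal K(X,Y)\,dX\,dY .
\end{equation}
Here $\mathcal K$ is a constant multiple of the kernel of the operator $S_0(T_0S_0)^{L-1}$. The operator $S_0$ is multiplication by the Boltzmann weight of the plaquettes inside one hyperplane. The operator $T_0$ has the kernel $\int e^{-b|X-Y^g|^2/2}dg$, where $g$ runs over the gauge transformations of the hyperplane.

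The Gaussian kernel is positive semidefinite and commutes with the orthogonal projection on gauge invariant functions, so $T_0\ge0$. It follows that
\[
S_0(T_0S_0)^{L-1}=S_0^{1/2}\big(S_0^{1/2}T_0S_0^{1/2}\big)^{L-1}S_0^{1/2}\ge0 ,
\]
and $\mathcal K$ is a continuous positive semidefinite kernel. This is the usual positivity of the transfer matrix \cite{Lu,OS}.

Let $\mathcal V$ be the real Euclidean space of all families $(z_e)$ of complex $N\times N$ matrices. Let $\Xi\in\mathcal V$ be independent of $(X,Y)$, with density proportional to $e^{-2b|\Xi|^2}$, and put
\[
Z=\tfrac12(X+Y)+\Xi .
\]
For constant $h$, the next inequality is the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS}; see \cite{BS} for infrared bounds in gauge theory. To include parallel transport we need $h$ to depend on the field.

\begin{prop}\label{gd}
Let $\mathcal O\subset\mathcal V$ be open and convex, and let $h:\mathcal O\to\mathcal V$ be a $C^1$ map with $\|Dh\|\le1/2$. Then
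\[
\E\Big[\mathbf 1_{\mathcal O}(Z)\,e^{2b\,h(Z)\cdot(X-Y)-2b|h(Z)|^2}\det\big(1-Dh(Z)^2\big)^{1/2}\Big]\le1 .
\]
\end{prop}

\begin{proof}
Define
\[
\Omega(z,z')=c\iint\mathcal K(X,Y)\,e^{-b|X-z|^2-b|Y-z'|^2}\,dX\,dY ,
\]
with $c$ chosen so that $\int\Omega(z,z)\,dz=1$. We have $|X-z|^2+|Y-z|^2=\frac12|X-Y|^2+2|z-\frac12(X+Y)|^2$. So, by \eqref{slab}, the integrand at $z'=z$ is the joint density of $(X,Y,Z)$. The expectation in question thus equals
\[
\int_{\mathcal O}\Omega\big(z+h(z),z-h(z)\big)\det(1+Dh)^{1/2}\det(1-Dh)^{1/2}\,dz .
\]
The kernel $\Omega$ is positive semidefinite, so $\Omega(z,z')\le\Omega(z,z)^{1/2}\Omega(z',z')^{1/2}$. Both maps $z\mapsto z\pm h(z)$ are injective on $\mathcal O$. The Cauchy inequality and a change of variables in each factor give the bound $\int\Omega(z,z)\,dz=1$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:main}

We treat $U(N)$ first and return to $SU(N)$ at the end of the section. Proposition~\ref{gd} enters through the following lemma. Its second part says that a covariant sum of plaquettes is no larger, in operator norm, than a sum of independent ones.

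\begin{lem}\label{curv}
{\rm(a)} For every plaquette $q$, $\|U_q-1\|\le12\beta^{-1/2}$ w.o.p.

{\rm(b)} Fix a box in $\Pi$ and a vertex $o$ in it. For every edge $e$ of the box, fix a real number $r_e$ and a path in the box from $o$ to the initial vertex of $e$. Let $g_e$ be the holonomy of this path. If $\beta$ exceeds a constant depending only on the box and the paths, then w.o.p.
\[
\Big\|\sum_e r_e\,g_e\big(U_{q(e)}-1\big)g_e^*\Big\|\le16\,|r|\,\beta^{-1/2}.
\]
\end{lem}

The norms in the lemma are gauge invariant, so the bounds may be used in any gauge.

We regard functions on oriented vertices, edges and plaquettes of $\Z^d$ as chains. Let $\partial$ be the boundary operator and $\partial^*$ its adjoint, so that $(\partial^*B)_q$ is the sum of $B_e$ around $q$. Denote by $(x;\nu,\mu)$ the plaquette at $x$ spanned by the directions $\nu<\mu$, and put
\[
|r|_*=\sum_{\nu<\mu}\ \sum_{k\in\Z}\Big(\sum_{x:\,x_\mu=k}r(x;\nu,\mu)^2\Big)^{1/2}\ \ge\ |r| .
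\]

\begin{lem}\label{chains}
For every $\delta>0$ there are finitely supported real chains, $a$ on edges and $r$ on plaquettes, such that
\[
\partial\partial^*a=J-\partial r,\qquad |r|_*\le\delta,\qquad
\big|\langle a,J\rangle-\sigma^2\big|\le\delta,\qquad \big||\partial^*a|^2-\sigma^2\big|\le\delta .
\]
\end{lem}

\textbf{The coordinates.} Take a small $\delta$, to be specified below, and the corresponding $a,r$. Choose a box $\mathfrak B$ whose interior contains $\Gamma$ and the supports of $a$ and $r$. Choose $L_0$ so that $\mathfrak B$ and its neighbouring vertices embed in the torus. Fix an orientation of every edge, with the edges of $\Gamma$ oriented along $\Gamma$, and let $e_0$ be the last edge of $\Gamma$.

The boundary of $\mathfrak B$ is a connected graph. Let $\mathcal T$ be a spanning tree of $\mathfrak B$ which contains a spanning tree of the boundary and all edges of $\Gamma$ except $e_0$. There is a function $\chi$ on vertices, vanishing on the boundary and outside $\mathfrak B$, with $\partial^*\chi=a$ on $\mathcal T$. Set
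\[
\hat a=\frac{a-\partial^*\chi}{\langle a,J\rangle},\qquad
\varphi=\partial^*\hat a=\frac{\partial^*a}{\langle a,J\rangle},\qquad
\kappa=|\varphi|^2,\qquad t=(\kappa\beta)^{-1/2}.
\]
Then $\hat a=0$ on $\mathcal T$, and $\hat a_{e_0}=\langle\hat a,J\rangle=1$. Every plaquette containing an edge with $\hat a_e\ne0$ lies in $\mathfrak B$. As $\delta\to0$ we have $\kappa\to\sigma^{-2}$ and $\kappa\langle a,J\rangle\to1$, so we may assume that $\kappa\le4\sigma^{-2}$ and $\kappa\langle a,J\rangle\ge1/2$.

Fix the gauge $U_e=1$ on $\mathcal T$. Then $U_\Gamma=U_{e_0}$. Using the principal logarithm, define Hermitian matrices $H$ and $B_e$ by
\begin{equation}\label{coord}
U_{e_0}=e^{itH},\qquad \widetilde U_e=e^{-it\hat a_eH}U_e=e^{itB_e},
\end{equation}
and put $B_{-e}=-B_e$. Note that $B_e=0$ on $\Gamma$. Let $\F_N$ be generated by all the $\widetilde U_e$.

For fixed $U_{e_0}$, the map $U_e\mapsto\widetilde U_e$ preserves the Haar measure on each edge outside $\mathcal T\cup\{e_0\}$. Hence, given $\F_N$, the matrix $e^{itH}$ has a density with respect to the Haar measure which is proportional to $e^{-NS(H)}$, where
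\begin{equation}\label{S}
S(H)=\frac\beta2\sum_{q\subset\mathfrak B}\Tr(1-U_q)(1-U_q^*),\qquad U_e=e^{it\hat a_eH}e^{itB_e}.
\end{equation}

\textbf{The conditional law is close to the GUE.} In this step the constants in $O(\cdot)$ may depend on $d,\Gamma,\delta$, but not on $\beta,N,L$.

The holonomy of a closed path in a box is a product of conjugates of plaquette matrices of that box and their inverses. The number of factors depends only on the path. Apply this and Lemma~\ref{curv}(a) to $\Gamma$, in the smallest box containing it. We obtain $R\ge6$, depending on $d$ and $\Gamma$ but \emph{not on $\delta$}, such that $\|H\|\le R/8$ w.o.p.

Applying the same argument to the cycles which the edges of $\mathfrak B$ close in $\mathcal T$, we get $U_e=1+O(t)$ in $\mathfrak B$ w.o.p. Thus there is $M=O(1)$ such that w.o.p.
\begin{equation}\label{Bbound}
\|B_e\|\le M\qquad\text{for all }e\subset\mathfrak B .
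\end{equation}
For such $B$ and for $\|H\|\le R$,
\begin{equation}\label{lin}
U_q-1=it\big(\varphi_qH+(\partial^*B)_q\big)+O(t^2).
\end{equation}
Since $\beta t^2=1/\kappa$, the terms of second order in the matrices $H,B_e$ contribute to \eqref{S}, up to a quantity independent of $H$,
\[
\tfrac12\Tr H^2+\Tr HB_*,\qquad B_*=\kappa^{-1}\sum_q\varphi_q(\partial^*B)_q .
\]
By Lemma~\ref{chains} and the vanishing of $B$ on $\Gamma$,
\begin{equation}\label{bianchi}
\kappa\langle a,J\rangle\,B_*=\langle J,B\rangle-\langle r,\partial^*B\rangle=-\sum_qr_q(\partial^*B)_q .
\end{equation}
Now apply Lemma~\ref{curv}(b) to each term in the definition of $|r|_*$, with paths inside $\mathfrak B$. In our gauge $g_e=1+O(t)$, so for large $\beta$, w.o.p.,
\[
\Big\|\sum_qr_q(U_q-1)\Big\|\le16\,\delta\beta^{-1/2}+O(t^2).
\]
We combine this with \eqref{lin}, \eqref{bianchi} and $|\langle r,\varphi\rangle|\le\delta\sqrt\kappa$, and find that w.o.p.
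\begin{equation}\label{Bstar}
\|B_*\|\le4\sigma^{-1}(16+R)\,\delta+O(t).
\end{equation}

Let us call a real function $\Phi$ on the Hermitian matrices of norm at most $R$ \emph{$\eps$-small} if
\begin{equation}\label{small}
\Phi(H)=\sum_wc_w\Tr w,\qquad \sum_w|c_w|\,20^{|w|}\le\eps .
\end{equation}
Here $w$ runs over the words in the letter $C_0=H/R$ and in finitely many \emph{external letters} $C_1,C_2,\dots$, which are fixed matrices of norm at most one. The length of $w$ is denoted by $|w|$.

Expand the exponentials in \eqref{S}, with the matrices $B_e/M$ as external letters. The sum of the absolute values of the coefficients of the words of length $m$ is at most $\beta(Ct)^m/m!$, with $C=O(1)$. So the words of length $m\ge3$ form an $O(\beta t^3)=O(t)$-small function. The term $\Tr HB_*$ is $400R\|B_*\|$-small.

Consequently, given $\eps>0$, we can choose first $\delta$ and then $\beta_0$ so that $t\le\eps$ and, under \eqref{Bbound} and \eqref{Bstar},
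\[
S(H)=\mathrm{const}+\tfrac12\Tr H^2+\Phi(H)\quad\text{for }\|H\|\le R,\qquad\text{with $\Phi$ $\eps$-small}.
\]
Call a realization of $\F_N$ \emph{good} if \eqref{Bbound} and \eqref{Bstar} hold and $\P(\|H\|>R/4\mid\F_N)\le1/N$. By Markov's inequality, the good realizations have probability tending to one. On the others we put $\zeta_N(x)=\sigma\beta^{-1/2}x$.

Fix a good realization. We may condition on $\|H\|\le R$, which changes probabilities by at most $1/N$, and we may assume $2tR<\pi$. By Weyl's formula, the eigenvalues $\lambda_j=\theta_j/t$ of $H$ then have a density on $[-R,R]^N$ proportional to
\begin{equation}\label{eig}
\prod_{i<j}\big|e^{it\lambda_i}-e^{it\lambda_j}\big|^2\exp\Big\{-\frac N2\sum_j\lambda_j^2-N\Psi(\lambda)\Big\},
\end{equation}
where, with $\Lambda=\mathrm{diag}(\lambda)$,
\[
\Psi(\lambda)=-\frac1N\log\int_{U(N)}e^{-N\Phi(V\Lambda V^*)}\,dV .
\]

\textbf{Transport to the GUE.} Integrals of this type were studied in \cite{CGM,GN,FG}. The change of variables below follows the idea of \cite{Sh,BFG,FG}. The universality theorem of \cite{FG} assumes that the traces of the external matrices have a $1/N$-expansion. We have no such information about the $B_e$, so we use the next lemma, which requires only \eqref{small}.

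\begin{lem}\label{force}
Let $\Phi$ be $\eps$-small with $\eps\le1/16$, and let $\lambda\in[-R,R]^N$. Then

{\rm(a)} $|\partial_i\Psi(\lambda)|\le\eps$ for all $i$, and $\|\Hess\Psi(\lambda)\|\le2\eps$;

{\rm(b)} there is a function $f_\lambda$, holomorphic in $|z|<5R$, real on the real axis, bounded by $2\eps$ and continuous in $\lambda$, such that, with an absolute constant $C$,
\[
|\partial_i\Psi(\lambda)-f_\lambda(\lambda_i)|\le C/N,\qquad i=1,\dots,N .
\]
\end{lem}

Fix $\eta_1\in(0,1/2)$. Let $\mathcal C$ be the set of functions $\psi$ which are holomorphic in $|x|<4R$, real on the real axis and bounded by $\eta_1$. This set is convex, and compact for locally uniform convergence. For $\psi\in\mathcal C$ put $\zeta(x)=x+\psi(x)$ and $\lambda^\psi=(\zeta(\gamma_j))_{j\le N}$, and define
\begin{gather*}
\ell(x,y)=\log\frac{2\sin\big(t(\zeta(x)-\zeta(y))/2\big)}{t(x-y)},\\
E_\psi(x)=-\frac{\psi(x)^2}2-\int_0^{\zeta(x)}f_{\lambda^\psi}(z)\,dz+\frac2N\sum_j\ell(x,\gamma_j).
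\end{gather*}
For $|x|<4R$ and $y\in[-2,2]$, the maximum principle gives
\[
\Big|\frac{\psi(x)-\psi(y)}{x-y}\Big|\le\frac{2\eta_1}{4R-2}\le\frac{\eta_1}5 .
\]
Therefore $|\ell(x,y)|\le2\eta_1/5+CR^2t^2$. If $\eps$ is small enough in terms of $R$ and $\eta_1$, then
\[
|E_\psi|\le\eta_1^2/2+10R\eps+4\eta_1/5+2CR^2\eps^2\le2\eta_1 .
\]
By the maximum principle again, $\psi\mapsto(E_\psi(x)-E_\psi(0))/x$ maps $\mathcal C$ into itself. This map is continuous, so it has a fixed point by the Schauder--Tychonoff theorem. The map is also measurable in the $\widetilde U_e$, so a fixed point can be chosen $\F_N$-measurably by the Kuratowski--Ryll-Nardzewski selection theorem.

We take this $\psi$ from now on. Differentiating the fixed point equation, we get
\begin{equation}\label{fixed}
\zeta(x)\zeta'(x)-x+\zeta'(x)f_{\lambda^\psi}(\zeta(x))-\frac2N\sum_j\partial_x\ell(x,\gamma_j)=0 .
\end{equation}

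The function $\zeta$ is increasing on $[-2R,2R]$. The preimage $I$ of $[-R,R]$ in this interval contains $[-5/2,5/2]$. Let $\Q$ be the law of the ordered GUE eigenvalues, with density proportional to
\begin{equation}\label{gue}
p(x)=\mathbf 1_{x_1>\dots>x_N}\prod_{i<j}(x_i-x_j)^2\,e^{-N\sum_jx_j^2/2}.
\end{equation}
Substitute $\lambda_j=\zeta(x_j)$ in \eqref{eig}, and note that $\ell(x,x)=\log\zeta'(x)$ accounts for the Jacobian. The law of $x$ then has a density with respect to $\Q$ proportional to $\mathbf 1_{I^N}e^{-N\R}$, where
\[
\R(x)=\frac12\sum_i\big(\zeta(x_i)^2-x_i^2\big)+\Psi\big(\zeta(x_1),\dots,\zeta(x_N)\big)-\frac1N\sum_{i,j}\ell(x_i,x_j).
\]
By \eqref{fixed} and Lemma~\ref{force}(b), at the point $\gamma=(\gamma_j)$,
\[
\partial_i\R(\gamma)=\zeta'(\gamma_i)\big(\partial_i\Psi(\lambda^\psi)-f_{\lambda^\psi}(\lambda^\psi_i)\big)=O(1/N).
\]
By Cauchy's estimates, the first three derivatives of $\psi$ on $[-2R,2R]$ and the second derivatives of $\ell$ on $[-2R,2R]^2$ are bounded by $C_R(\eta_1+\eps)$. Together with Lemma~\ref{force}(a), this gives $\|\Hess\R\|\le C_R'(\eta_1+\eps)$ on $I^N$. For small $\eta_1$ and $\eps$, the function $\R$ therefore satisfies the hypotheses of the following lemma.

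\begin{lem}\label{compare}
Let $I\supset[-5/2,5/2]$ be a compact interval, and let $\R\in C^2(I^N)$ satisfy
\[
\|\Hess\R\|\le1/10,\qquad|\nabla\R(\gamma)|\le c_0N^{-1/2}.
\]
Let $\Q_\R$ be the law with density proportional to $\mathbf 1_{I^N}e^{-N\R}$ with respect to $\Q$. Then statements {\rm(i)--(iii)} of Theorem~\ref{main} hold under $\Q_\R$, with $\theta_j=x_j$, $\zeta_N(x)=x$ and trivial $\F_N$. For fixed $c_0$ the convergence is uniform in $I$ and $\R$.
\end{lem}

Put $\zeta_N=t\zeta$, so that $\theta_j=\zeta_N(x_j)$. The bound \eqref{close} holds if $\eta_1$ and $\delta$ are small, because $t\sqrt\beta\to\sigma$ as $\delta\to0$. The constants are thus chosen in the order $R$, $\eta_1$, $\eps$, $\delta$, and finally $L_0$ and $\beta_0$.

Lemma~\ref{compare} applies uniformly over the good realizations. Statement (i) follows since $\zeta_N'$ is bounded on $I$. Statement (ii) follows from
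\[
\zeta_N(2+sN^{-2/3})=\zeta_N(2)+\zeta_N'(2)\,sN^{-2/3}+O(N^{-4/3})
\]
and the continuity of $F_k$. Statement (iii) follows since $\vartheta_j=N\int_{-\infty}^{x_j}\rho_{sc}$, with $\rho_{sc}$ extended by zero. This proves the theorem for $U(N)$.

\medskip
\textbf{The group $SU(N)$.} Section~\ref{s:gd} and Lemma~\ref{curv} need no change. In \eqref{coord}, write the principal logarithm of $U_{e_0}$ as $it(H+\tau)$, with $\Tr H=0$ and a scalar $\tau\in2\pi\Z/(tN)$. Then $|\tau|\le R/8$ and $\|H\|\le R/4$ w.o.p. All the $\widetilde U_e$ belong to $SU(N)$. Since $B_{e_0}=\tau$, the scalar $\tau$ is $\F_N$-measurable, and we add $|\tau|\le R/8$ to the definition of a good realization.

The term $\langle J,B\rangle=\tau$ in \eqref{bianchi} now contributes a multiple of $\Tr H=0$ to $S$, so it can be dropped from $B_*$. We arrive as before at the density \eqref{eig}, restricted to the hyperplane $\sum\lambda_j=0$.

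Let $\lambda_j'=\lambda_j+\omega_0$, where $\omega_0$ is an independent centred Gaussian variable of variance $N^{-2}$. The vector $\lambda'$ lies in $[-R/2,R/2]^N$ with probability tending to one. On this cube it has the density \eqref{eig} with $\Psi$ replaced by
\[
\widetilde\Psi(\lambda')=\Psi(\lambda'_1-m,\dots,\lambda_N'-m),\qquad m=N^{-1}\sum_j\lambda_j' .
\]
The function $\widetilde\Psi$ satisfies the conclusions of Lemma~\ref{force} with $R/2\ge3$ and $2\eps$ in place of $R$ and $\eps$. Indeed, the role of $f$ is played by $f_\lambda(z-m)-N^{-1}\sum_j\partial_j\Psi(\lambda)$, with $\lambda_j=\lambda_j'-m$. The transport step used only these conclusions and $R\ge3$, so it applies to $\lambda'$. The shift $\omega_0$ is $O(1/N)$ in probability and does not affect (i) or (ii). We take $\zeta_N=t(\zeta+\tau)$. \qed

\begin{proof}[Proof of Corollary~\ref{explicit}]
Put $u=(3\pi K/2N)^{2/3}$, which is of order $N^{-1/2}$. Then $2-\gamma_K=u+O(N^{-3/4})$ and $2-\gamma_{8K}=4u+O(N^{-3/4})$. By (i) with $\xi=1/100$, with probability tending to one,
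\[
\theta_K=\zeta_N(2)-\zeta_N'(2)u+o(N^{-2/3}),\qquad
\theta_{8K}=\zeta_N(2)-4\zeta_N'(2)u+o(N^{-2/3}).
\]
Hence $\theta_*=\zeta_N(2)+o(N^{-2/3})$ and $w_*=\zeta_N'(2)N^{-2/3}(1+o(1))$. It remains to use (ii).
\end{proof}

\section{Auxiliary Results}\label{s:aux}

\begin{proof}[Proof of Lemma~\ref{curv}]
The unit sphere of $\mathbb C^N$ has a $1/4$-net with at most $9^{2N}$ points. For any matrix $A$ we have $\|A\|\le2\max\Re v^*Aw$, where $v,w$ run over the net. Since $9^4<e^9$, Markov's inequality gives the following implication for a random matrix $A$ and an event $\G$:
\begin{equation}\label{net}
\sup_{|v|=|w|=1}\E\big[\mathbf 1_\G\,e^{2N\sqrt\beta\,\Re v^*Aw}\big]\le e^{mN}
\ \Longrightarrow\
\P\big(\G,\ \|A\|>(m+10)\beta^{-1/2}\big)\le e^{-N}.
\end{equation}

(a) In Proposition~\ref{gd} take $h$ constant, with the single nonzero component $h_e=\beta^{-1/2}vw^*$. This gives the hypothesis of \eqref{net} for $A=X_e-Y_e$ with $m=2$. Since $\|U_{q(e)}-1\|=\|X_e-Y_e\|$, part (a) follows. The Gaussian matrix $\Xi_e$ satisfies the same hypothesis, so $\|\Xi_e\|\le12\beta^{-1/2}$ w.o.p.

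(b) We may assume $|r|=1$. Below, $C$ depends only on the box and the paths. Let $\G$ be the event that $\|X_e-Y_e\|$ and $\|\Xi_e\|$ are at most $12\beta^{-1/2}$ on all edges of the box. It holds w.o.p. Let $\mathcal O$ be the set of $z\in\mathcal V$ with $\|z_e\|<2$ on these edges. Let $g_e(z)$ be the product of the matrices $z_f$ along the path chosen for $e$, with adjoints on reversed edges. For unit vectors $v,w$ put
\[
h_e(z)=\beta^{-1/2}r_e\,g_e(z)^*\,vw^*\,g_e(z)\,z_e
\]
on the edges of the box, and $h_e=0$ elsewhere. Then
\[
h(Z)\cdot(X-Y)=\beta^{-1/2}\Re v^*Aw,\qquad A=\sum_er_e\,g_e(Z)(X_e-Y_e)Z_e^*g_e(Z)^* .
\]

On $\mathcal O$, the derivative $Dh$ is a sum of at most $C$ linear maps, each of norm at most $C\beta^{-1/2}$. Each of them acts on a variation of one $z_f$ only through its product with a single vector, and so has real rank at most $2N$. For large $\beta$ we thus have $\|Dh\|\le1/2$ and
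\[
\det(1-Dh^2)^{1/2}\ge(1-C/\beta)^{CN}\ge e^{-N}.
\]
On $\G$ we have $\|Z_e-X_e\|\le18\beta^{-1/2}$ in the box. Hence, for large $\beta$, $Z\in\mathcal O$ and $2b|h(Z)|^2\le4N$. Proposition~\ref{gd} now yields the hypothesis of \eqref{net} with $m=5$, so $\|A\|\le15\beta^{-1/2}$ w.o.p.

Finally, $U_{q(e)}-1=(X_e-Y_e)Y_e^*$. So on $\G$ the sum in the lemma differs from $A$ by at most $C/\beta$ in norm, and (b) follows for large $\beta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{force}]
Denote by $\langle\cdot\rangle$ the expectation for the measure on $U(N)$ with density proportional to $e^{-N\Phi(V\Lambda V^*)}$. Conjugating inside the traces, we evaluate all words at $C_0=\Lambda/R$ and at $V^*C_lV$, $l\ge1$. Every word then has norm at most one.

For anti-Hermitian $A$, let $\partial_A$ be the derivative along $V\mapsto Ve^{sA}$. Extend $\partial_A$ to all matrices $A$ by complex linearity. It annihilates $C_0$ and sends an external letter $C$ to $CA-AC$. For $u\in\mathbb R^N$, let $\partial_u$ be the derivative along $\lambda\mapsto\lambda+su$.

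(a) A trace of a product of contractions and of two matrices $A,A'$ is bounded by $|A||A'|$. Since $\sum|c_w||w|^2\le\eps$, we get
\[
|\partial_i\Phi|\le\eps,\qquad|\partial_u^2\Phi|\le\eps|u|^2,\qquad
|\partial_A\partial_u\Phi|\le2\eps|A||u|,\qquad|\partial_A^2\Phi|\le4\eps|A|^2 .
\]
All our functions are unchanged when $V$ is multiplied by a phase, so we may integrate over $SU(N)$. Its Ricci curvature in the metric $|A|^2$ is $N/2$, while $\Hess(N\Phi)\ge-N/4$. The Bakry--\'Emery criterion \cite[Section 4.4]{AGZ} gives
\begin{equation}\label{poinc}
\Var g\le\frac4N\big\langle|\nabla g|^2\big\rangle .
\end{equation}
Now $\partial_i\Psi=\langle\partial_i\Phi\rangle$ and $\partial_u^2\Psi=\langle\partial_u^2\Phi\rangle-N\Var\partial_u\Phi$. By \eqref{poinc}, $N\Var\partial_u\Phi\le16\eps^2|u|^2\le\eps|u|^2$. This proves (a). The inequality \eqref{poinc} also shows that, for every word $w$,
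\begin{equation}\label{vartr}
\Var(\tr w)\le32\,|w|^2N^{-2}.
\end{equation}

(b) Let $\mathcal W$ be the Banach algebra of formal sums $\sum b_ww$ with the norm $\sum|b_w|10^{|w|}$. Fix $i$, and define $\tau_\lambda(w)=\langle\tr w\rangle$ and $\omega(w)=\langle w_{ii}\rangle$. Both are bounded by one on words. In what follows, $\sum_{w=w_1Cw_2}$ denotes the sum over all occurrences of an external letter $C$ in $w$. We have $\partial_i\Psi=\omega(\mathcal P)$ and $\partial_A\Phi=\Tr A\mathcal D$, where
\[
\mathcal P=\frac1R\sum_wc_w\sum_{w=w_1C_0w_2}w_2w_1,\qquad
\mathcal D=\sum_wc_w\sum_{w=w_1Cw_2}(w_2w_1C-Cw_2w_1).
\]
By \eqref{small}, $\|\mathcal P\|_{\mathcal W}\le\eps$ and $\|\mathcal D\|_{\mathcal W}\le2\eps$.

Integration by parts gives $\langle\partial_Ag\rangle=N\langle g\,\partial_A\Phi\rangle$. We take for $A$ the matrix unit $E_{kl}$ and $g=(wE_{ii})_{kl}$, and sum over $k,l$. Since $\sum_{k,l}(Y_1E_{kl}Y_2)_{kl}=\Tr Y_1\Tr Y_2$, we obtain the Schwinger--Dyson equation
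\begin{equation}\label{sd}
\sum_{w=w_1Cw_2}\big\langle\tr(w_1C)\,(w_2)_{ii}-\tr(w_1)\,(Cw_2)_{ii}\big\rangle=\omega(\mathcal Dw).
\end{equation}
By \eqref{vartr}, replacing each normalized trace by its mean changes the left side by $O(|w|^2/N)$. If $w$ begins with an external letter, then the second term with empty $w_1$ equals $-\omega(w)$.

This leads us to define an operator $T_z$ on $\mathcal W$. It sends the empty word to $0$, and $C_0w$ to $(z/R)w$. If $w$ begins with an external letter, then
\[
T_zw=\sum_{w=w_1Cw_2}\tau_\lambda(w_1C)\,w_2-\sum_{\substack{w=w_1Cw_2\\ w_1\ne\emptyset}}\tau_\lambda(w_1)\,Cw_2-\mathcal Dw .
\]
Each proper suffix of $w$ occurs at most twice in the two sums. Hence, for $|z|<5R$,
\[
\|T_z\|\le\max\Big\{\frac{|z|}{10R},\ \frac29+2\eps\Big\}\le\frac12 .
\]
Let $\omega_\emptyset$ be the functional giving the coefficient of the empty word. Since $C_0$ is diagonal, $\omega(C_0w)=(\lambda_i/R)\omega(w)$. Together with \eqref{sd}, this gives
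\[
\omega\circ(1-T_{\lambda_i})=\omega_\emptyset+\omega',\qquad\|\omega'\|_{\mathcal W^*}\le C/N .
\]
Therefore $\partial_i\Psi=f(\lambda_i)+O(1/N)$, where
\[
f(z)=\omega_\emptyset\big((1-T_z)^{-1}\mathcal P\big).
\]
This function does not depend on $i$. It is holomorphic and bounded by $2\eps$ in $|z|<5R$. Each $\tau_\lambda(w)$ is continuous in $\lambda$, so $T_z$ is strongly continuous in $\lambda$, and the Neumann series shows that $f$ is continuous in $\lambda$. Since $\partial_i\Psi$ is real, we may take $f_\lambda(z)=\frac12\big(f(z)+\overline{f(\bar z)}\big)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{compare}]
Put $D=|x-\gamma|$. By the hypotheses, on $I^N$,
\begin{equation}\label{Rb}
|\nabla\R(x)|\le D/10+c_0N^{-1/2},\qquad|\R(x)-\R(\gamma)|\le D^2/10+C/N .
\end{equation}
Let $\G_\xi$ be the event that $|x_j-\gamma_j|\le N^{-2/3+\xi}\hat\jmath^{\,-1/3}$ for all $j$. For small $\xi$ and large $N$ it is contained in $I^N$, and $D\le CN^{-1/2+\xi}$ on it. By Proposition~\ref{guefacts}(a), the median $m_D$ of $D$ under $\Q$ satisfies the same bound. Using $D^2\le2m_D^2+2(D-m_D)^2$ and Proposition~\ref{guefacts}(b), we get
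\[
\int e^{ND^2/5}\,d\Q\le e^{CN^{2\xi}} .
\]
Restricting to $\G_\xi$, we also see that $\int_{I^N}e^{-N(\R-\R(\gamma))}d\Q\ge e^{-CN^{2\xi}}$. By \eqref{Rb} and the Cauchy inequality, $\Q_\R(\mathcal A)\le e^{CN^{2\xi}}\Q(\mathcal A)^{1/2}$ for every event $\mathcal A$. Since $\xi$ is arbitrarily small,
\begin{equation}\label{transfer}
\Q(\mathcal A_N)\le e^{-N^c}\ \text{ for some }c>0\text{ and all large }N\quad\Longrightarrow\quad\Q_\R(\mathcal A_N)\to0 .
\end{equation}
With Proposition~\ref{guefacts}(a), this proves (i).

Next we prove (iii). For fixed $u_0$, the integral in (iii) is a function of the GUE points in an interval containing $O(N^\alpha)$ points on average. It changes by $O(1)$ when a point is added or removed. By Proposition~\ref{guefacts}(d), its mean under $\Q$ is $2N^\alpha(\E_{\rm sine}G+o(1))$, uniformly in $u_0$. By Proposition~\ref{pp}, for every $\eps'>0$ it deviates from its mean by more than $\eps'N^\alpha$ with probability at most $5e^{-c'N^\alpha}$. The integral is Lipschitz in $u_0$, so a union bound over integer $u_0$ and \eqref{transfer} give (iii).

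To prove (ii) we condition on the interior eigenvalues, as in \cite{BEY}, and then use monotonicity. Let $\xi=1/100$, $\G=\G_\xi$, $K=\lfloor N^{1/2}\rfloor$ and $y=(x_j)_{K<j\le N-K}$. Let $\mathcal Y$ be the set of $y$ with $\Q(\G^c\mid y)\le1/N$. By Markov's inequality and \eqref{transfer}, the event $\G\cap\{y\in\mathcal Y\}$ has probability tending to one under both $\Q$ and $\Q_\R$.

For fixed $y$, the section of $\G$ is convex and has diameter at most $CN^{-2/3+\xi}K^{1/6}$. By \eqref{Rb}, the oscillation of $N\R$ on it is at most
\[
CN\cdot N^{-1/2+\xi}\cdot N^{-2/3+\xi}K^{1/6}\le CN^{-1/12+2\xi}\to0 .
\]
Let $\mathcal A_s=\{x_j\le2+s_jN^{-2/3},\ j\le k\}$. It follows that, uniformly in $y\in\mathcal Y$,
\begin{equation}\label{same}
\Q_\R(\mathcal A_s\mid y,\G)=\Q(\mathcal A_s\mid y)+o(1).
\end{equation}

It remains to show that the right side hardly depends on $y$. Any $y,y'\in\mathcal Y$ satisfy
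\[
|y_j-y_j'|\le h:=2N^{-2/3+\xi}K^{-1/3},\qquad\text{and}\qquad h':=N^{2/3}h\to0 .
\]
Let $p_h(x)=p(x_1-h,\dots,x_N-h)$, with $p$ from \eqref{gue}. The function $u\mapsto\log u_+$ is concave, so $p(x)p(x')\le p(x\wedge x')p(x\vee x')$. Moreover, $p_h$ is a constant multiple of $p(x)e^{Nh\sum x_j}$, and the last factor is increasing. Hence
\[
p(x)\,p_h(x')\le p(x\wedge x')\,p_h(x\vee x').
\]
Freeze the interior coordinates of $x$ at $y$, and those of $x'$ at $y'+h\ge y$. Proposition~\ref{holley} shows that the law $\Q(\cdot\mid y)$ of the remaining coordinates is stochastically dominated by $\Q(\cdot\mid y')$ shifted by $h$. The same holds with $y$ and $y'$ interchanged. Therefore
\[
\Q(\mathcal A_{s-h'}\mid y')\le\Q(\mathcal A_s\mid y)\le\Q(\mathcal A_{s+h'}\mid y').
\]
We average over $y'\in\mathcal Y$ with respect to $\Q$ and use Proposition~\ref{guefacts}(c). This gives $\Q(\mathcal A_s\mid y)\to F_k(s)$ uniformly in $y\in\mathcal Y$, and (ii) follows from \eqref{same}.
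\end{proof}

\section{Appendix}

Here we collect the known results used above and construct the chains of Lemma~\ref{chains}. Part (a) of the first proposition is a special case of \cite[Theorem 2.4]{BEY}. Part (b) is Gaussian concentration combined with the Hoffman--Wielandt inequality. Parts (c) and (d) are the classical edge and bulk limits of the Hermite kernel; see \cite{TW,AGZ}.

\begin{prop}\label{guefacts}
The law $\Q$ has the following properties.

{\rm(a)} For every $\xi>0$ there is $c>0$ such that, for large $N$, the probability that $|x_j-\gamma_j|>N^{-2/3+\xi}\hat\jmath^{\,-1/3}$ for some $j$ is at most $e^{-N^c}$.

{\rm(b)} A $1$-Lipschitz function of $x\in\mathbb R^N$ deviates from its median by more than $u$ with probability at most $2e^{-Nu^2/2}$.

{\rm(c)} $\Q(x_j\le2+s_jN^{-2/3},\ j\le k)\to F_k(s)$, and $F_k$ is continuous.

{\rm(d)} The points $x_j$ form a determinantal process with a Hermitian kernel. In the variable $N\int_{-\infty}^x\rho_{sc}-u$, this kernel converges locally uniformly to the sine kernel, uniformly in $cN\le u\le(1-c)N$ for any $c>0$. Consequently, the process converges in total variation on bounded intervals.
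\end{prop}

\begin{prop}[Holley--Preston inequality; see \cite{Pr,KR}]\label{holley}
Let $f_1,f_2$ be probability densities on $\mathbb R^m$ with $f_1(x)f_2(x')\le f_1(x\wedge x')f_2(x\vee x')$ for all $x,x'$. Then $\int gf_1\le\int gf_2$ for every bounded increasing function $g$.
\end{prop}

\begin{prop}[Pemantle and Peres \cite{PP}]\label{pp}
Consider a determinantal process with a Hermitian kernel and a finite mean number $m$ of points. If $g$ changes by at most one when a point is added or removed, then
\[
\P\big(|g-\E g|\ge u\big)\le5\exp\Big\{-\frac{u^2}{16(u+2m)}\Big\}.
\]
\end{prop}

\begin{proof}[Proof of Lemma~\ref{chains}]
On $\Z^d$, the operator $\Delta=\partial\partial^*+\partial^*\partial$ commutes with $\partial$ and acts on each component of a chain as the graph Laplacian. Thus $P=1-\Delta/(4d)$ acts on each component as the transition operator of the lazy simple random walk, and $0\le P\le1$.

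Write $J=\partial\Sigma$ with a finitely supported chain $\Sigma$ on plaquettes. In particular, the Fourier transform of $J$ vanishes at the origin, so $\sigma^2<\infty$. For $n\ge1$ put
\[
r=P^n\Sigma,\qquad a=\frac1{4d}\sum_{k=0}^{n-1}P^kJ .
\]
Both chains have finite support. Since $\partial J=0$, we have $\partial a=0$, and so
\[
\partial\partial^*a=\Delta a=J-P^nJ=J-\partial r .
\]
By monotone convergence in the Fourier representation, the quantities
\[
\langle a,J\rangle=\langle J,\Delta^{-1}(1-P^n)J\rangle,\qquad
|\partial^*a|^2=\langle a,\Delta a\rangle=\langle J,\Delta^{-1}(1-P^n)^2J\rangle
\]
both tend to $\sigma^2$ as $n\to\infty$.

Finally, the distribution $p_n$ of the walk satisfies $p_n(x)\le Cn^{-d/2}e^{-c|x|^2/n}$. Therefore
\[
\sum_{k\in\Z}\Big(\sum_{x:\,x_\mu=k}p_n(x)^2\Big)^{1/2}\le Cn^{1/2}\,n^{-d/2}\,n^{(d-1)/4}=Cn^{-(d-1)/4}.
\]
By the triangle inequality, $|r|_*\le Cn^{-(d-1)/4}\sum_q|\Sigma_q|$. Since $d\ge2$, it suffices to take $n$ large.
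\end{proof}

\end{document}
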